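\documentclass[reqno,11pt]{article}
\usepackage{a4wide,enumerate,mathrsfs}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CD}{{\sf CD}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\newcommand{\HH}{\mathscr H}
\renewcommand{\d}{{\mathrm d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diam}{diam}
\newcommand{\vol}{{\rm vol}}

\title{Failure of the non-embedding theorem for nilpotent groups\\ in $\CD(0,N)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
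We show that every simply connected nilpotent Lie group, every Carnot group, every compact sub-Riemannian manifold and every doubling metric space of finite Lipschitz dimension admits a bi-Lipschitz embedding into a $\CD(0,N)$ space with $N<\infty$. The target spaces are limits of weighted half-spaces whose distance comes from a norm that agrees with the $l^\infty$-norm near the horizontal directions. It follows that a finitely generated group embeds quasi-isometrically into some $\CD(0,N)$ space exactly when it is virtually nilpotent. For $\RCD(0,N)$ targets the group has to be virtually abelian.
\end{abstract}

\tableofcontents

\section{Introduction}

The $\CD(0,N)$ condition of Lott, Sturm and Villani \cite{LV,Sturm} expresses non negative Ricci curvature and dimension at most $N$ through the convexity of entropies along optimal transports. (See Section \ref{sec:preli} for the definition. In this paper $N$ is always finite.) Finite dimensional normed spaces satisfy it, and the stronger $\RCD(0,N)$ condition \cite{AGS,Gigli} rules out the non Euclidean ones. By the Bishop--Gromov inequality every subset of a $\CD(0,N)$ space is doubling. For $\RCD(0,N)$ spaces there are further restrictions on the subsets. The following one was found by Pauls \cite{Pauls} for Alexandrov spaces of non negative curvature and then extended in \cite{HS}.

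\begin{theorem}[Huang and Sun]\label{thm:HS}
A non abelian simply connected nilpotent Lie group with a left-invariant Riemannian distance has no quasi-isometric embedding into an $\RCD(0,N)$ space.
\end{theorem}

The reason is that, after a blow-down, the horizontal directions of the group produce lines in the target, and lines split off Euclidean factors \cite{Gigli}. There is no such splitting in $\CD(0,N)$ spaces, and to our knowledge it has been open whether Theorem \ref{thm:HS} holds for them. The known results pointed towards a positive answer. The conclusion holds for finite dimensional normed targets \cite{Semmes}. The Heisenberg group satisfies no $\CD(K,N)$ condition \cite{Juillet}, and neither do sub-Riemannian manifolds with smooth measures \cite{RS} or, by the recent paper \cite{Carnot}, sub-Finsler Carnot groups. Moreover, the highly branching $\CD$ spaces of Magnabosco \cite{Mag1,Mag2}, which are counterexamples to several $\RCD$ theorems, are subsets of a normed plane.

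In this paper we show that the answer is negative for every nilpotent group. The idea comes from Rajala's counterexample to the local-to-global property \cite{Rajala}. He observed that for the $l^\infty$-norm a horizontal transport can be lifted vertically without changing its length. He used the lift to carry mass over a concave boundary, and paid for it with a larger dimension bound. We use the lift to cancel the negative Ricci curvature that is created by non commuting vector fields.

Consider the Heisenberg group with its vector fields $X,Y$ and $Z=[X,Y]$, and add a height $r>0$. Call $X,Y$ horizontal and $\partial_r,rZ$ vertical. If these four fields are orthonormal, then the distance at $r=0$ is comparable to the Carnot--Carath\'eodory distance, and the Ricci curvature is of order $-r^{-2}$. A weight $r^\alpha$ helps along those geodesics on which $\log r$ is strictly concave. It does nothing for the horizontal lines, since they stay at a constant height.

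We therefore replace the Euclidean unit ball by its Minkowski sum with the vertical unit disc. The new norm of $v=(v_H,v_V)$ satisfies
\begin{equation}\label{eq:face}
 \|v\|=\max\{|v_H|,|v_V|\}=|v_H|\qquad\text{if }|v_V|\le|v_H|,
\end{equation}
so lifting is again free. Because of this, an arbitrarily small perturbation that favours greater heights makes every geodesic move vertically at full speed. Then $(\log r)''\le-cr^{-2}$ along all unit speed geodesics, and a large $\alpha$ absorbs the negative curvature. The main work is to bound the curvature independently of the size of the perturbation. The argument needs little information about the vector fields, and it gives the following.

\begin{theorem}\label{thm:main}
Let $Z$ be one of the following metric spaces:
\begin{enumerate}[(i)]
\item a simply connected nilpotent Lie group with a left-invariant Riemannian distance, or a Carnot group with a Carnot--Carath\'eodory distance;
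\item a compact connected sub-Riemannian manifold, not necessarily equiregular;
\item a doubling metric space of finite Lipschitz dimension.
\end{enumerate}
Then $Z$ has a bi-Lipschitz embedding into a $\CD(0,N)$ space for some $N<\infty$.
\end{theorem}

For groups this gives a complete answer.

\begin{corollary}\label{cor:groups}
A finitely generated group has a quasi-isometric embedding into some $\CD(0,N)$ space if and only if it is virtually nilpotent.
\end{corollary}

It also shows that $\CD(0,N)$ spaces can be as hard to embed into Banach spaces as general doubling spaces.

\begin{corollary}\label{cor:banach}
There is a $\CD(0,N)$ space that has no bi-Lipschitz embedding into any Banach space with the Radon--Nikodym property, and that has $n$-point subsets of $L^1$-distortion at least $c\sqrt{\log n}$ for all $n$. There is also a $\CD(0,N)$ space that is not Markov $p$-convex for any $p<\infty$.
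\end{corollary}

The order $\sqrt{\log n}$ is the largest possible in a doubling space \cite{GKL}. Embedding questions of this kind for Riemannian manifolds were raised in \cite{EB} and \cite[Question 13]{Zolotov}. Our spaces are not Riemannian and we make no claim about those questions.

Several other ingredients are borrowed. A log-concave weight in the direction of the lift was used by Magnabosco \cite{Mag1,Mag2}, who built on work of Ketterer and Rajala \cite{KR}. Shrinking a nilpotent group along a radial variable goes back to Wei \cite{Wei}, and weighted half-spaces of Grushin type appear in \cite{PW,RS}. The Bochner computation below is of the kind used for general Hamiltonians in \cite{OhtaH}. For (iii) we adapt Assouad's embedding \cite{Assouad} and Dyn'kin's way of extending functions with a doubling measure, see \cite{VK}.

We have not tried to optimize $N$. We also do not know whether every doubling metric space has a bi-Lipschitz embedding into a $\CD(0,N)$ space.

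\section{Preliminaries}\label{sec:preli}

We write $|\cdot|$ for the Euclidean norm of vectors and for the Hilbert--Schmidt norm of matrices. A map has distortion at most $D$ if, after rescaling the target, it multiplies each distance by a factor between $1$ and $D$.

\subsection{Ricci curvature lower bounds in metric measure spaces}

Our metric measure spaces $(X,\sfd,\mm)$ are proper and geodesic, and $\mm$ is locally finite with full support. We denote by $W_2$ the quadratic transportation distance. Let $\mathcal{DC}_N$ consist of the continuous convex functions $U\colon[0,\infty)\to\R$ with $U(0)=0$ for which $s\mapsto s^NU(s^{-N})$ is convex. This last function is also non increasing. For a probability measure $\mu=\rho\mm+\mu^s$ with $\mu^s\perp\mm$ put
\[
 U_\mm(\mu)=\int_XU(\rho)\,\d\mm+U'(\infty)\mu^s(X).
\]
The space satisfies $\CD(0,N)$ if any two compactly supported probability measures $\mu_0,\mu_1$ are joined by a $W_2$-geodesic $(\mu_t)$ with
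\begin{equation}\label{eq:CD}
 U_\mm(\mu_t)\le(1-t)U_\mm(\mu_0)+tU_\mm(\mu_1)\qquad\text{for all }t\in[0,1]\text{ and }U\in\mathcal{DC}_N.
\end{equation}
This is the definition of \cite{LV,Villani}. The choices $U(\rho)=-\rho^{1-1/N'}$ with $N'\ge N$ give the condition of \cite{Sturm,Rajala}, so our results hold for both definitions.

We use three standard facts from \cite[Chapters 29 and 30]{Villani}. It is enough to check \eqref{eq:CD} for absolutely continuous $\mu_0$ and $\mu_1$. Every $\CD(0,N)$ space is doubling. Finally, the class of pointed $\CD(0,N)$ spaces in which the unit ball around the base point has measure one is compact in the pointed measured Gromov--Hausdorff topology.

\subsection{Optimal mass transportation and the Jacobian equation}

By a Finsler manifold we mean a connected manifold with norms $F$ on the tangent spaces such that $F^2$ is smooth and has positive definite fibrewise Hessian outside the zero section. This holds if and only if it holds for the dual norms $F^*$. The following is due to Ohta \cite[Sections 4 and 5]{Ohta}.

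\begin{proposition}\label{prop:ohta}
Let $\mm$ be a smooth positive measure on a complete Finsler manifold, and let $\mu_0,\mu_1\ll\mm$ be compactly supported probability measures. They are joined by a $W_2$-geodesic $\mu_t=(T_t)_\sharp\mu_0=\rho_t\mm$, where the curves $t\mapsto T_t(x)$ are minimizing geodesics. For every $t\in[0,1]$,
\begin{equation}\label{eq:jac}
 \rho_t(T_t(x))J_t(x)=\rho_0(x)\qquad\text{for $\mu_0$-almost every }x.
\end{equation}
Here $J_t(x)=1$ if $T_1(x)=x$. For $\mu_0$-almost every other $x$ there is a smooth function $u_0$ near $x$ such that $T_t(x)$ and $J_t(x)$ are the value and the $\mm$-Jacobian at $x$ of the map $y\mapsto\exp_y(t\nabla u_0(y))$, and $J_t(x)>0$ for $t<1$.
\end{proposition}

Up to sign, $u_0$ is the second order Taylor polynomial of the Kantorovich potential. Since $J_t(x)>0$, the method of characteristics gives, near each point $(t,T_t(x))$ with $t<1$, a smooth solution of
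\begin{equation}\label{eq:HJ}
 \partial_tu+\tfrac12F^*(\d u)^2=0,\qquad \d u\ne0.
\end{equation}
The maps above form the flow of its gradient, and so
\begin{equation}\label{eq:logJ}
 \frac{\d}{\d t}\log J_t(x)=(\dive_\mm\nabla u)(t,T_t(x)).
\end{equation}

\subsection{The spaces to be embedded}\label{sec:spaces}

Let $G$ be a simply connected nilpotent Lie group. Choose a basis $X_a$ of left-invariant vector fields and degrees $d_a\ge1$ so that the fields with $d_a\ge j$ span the $j$-th term of the lower central series. Then
\[
 [X_a,X_b]=\sum_{c\,:\,d_c\ge d_a+d_b}C_{ab}^cX_c .
\]
In the \emph{Riemannian case} $\sfd_G$ is the distance for which the $X_a$ are orthonormal. In the \emph{Carnot case} the basis is chosen so that only the terms with $d_c=d_a+d_b$ occur, and $\sfd_G$ is the Carnot--Carath\'eodory distance of the fields of degree one. Other choices of inner products give bi-Lipschitz equivalent distances.

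\begin{lemma}\label{lma:box}
If $\tau>0$ and a Lipschitz curve $\gamma\colon[0,1]\to G$ satisfies $\dot\gamma=\sum_au_aX_a$ with $|u_a|\le\tau^{d_a}$, then $\sfd_G(\gamma_0,\gamma_1)\le C\tau$, with $C$ independent of $\tau$ and $\gamma$.
\end{lemma}
\begin{proof}
In the Carnot case a dilation reduces the claim to $\tau=1$, where it is clear. In the Riemannian case we may assume $\tau\ge1$. The structure constants in the basis $\tau^{d_a}X_a$ are then bounded independently of $\tau$. The Magnus expansion writes $\log(\gamma_0^{-1}\gamma_1)$ as a finite sum of iterated integrals of brackets of the velocity. Hence $\gamma_0^{-1}\gamma_1=\exp(\sum x_aX_a)$ with $|x_a|\le C\tau^{d_a}$. Now apply Guivarc'h's estimate \cite{Guivarch},
$\sfd_G(1,\exp(\sum x_aX_a))\le C(1+\max_a|x_a|^{1/d_a})$.
\end{proof}

A compact sub-Riemannian manifold is a closed manifold $M_0$ with smooth bracket generating vector fields $X_1,\dots,X_k$ and their Carnot--Carath\'eodory distance $\sfd_{cc}$. For a word $w=(i_1,\dots,i_l)$ write $|w|=l$ and $X_w=[X_{i_1},[X_{i_2},\dots,X_{i_l}]]$. Fix $s$ so that the $X_w$ with $|w|\le s$ span every tangent space. Nagel, Stein and Wainger \cite{NSW} proved the analogue of Lemma \ref{lma:box}: for Lipschitz curves $\gamma\colon[0,1]\to M_0$,
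\begin{equation}\label{eq:NSW}
 \dot\gamma=\sum_{|w|\le s}u_wX_w\ \text{ with }\ |u_w|\le\tau^{|w|}\quad\Longrightarrow\quad\sfd_{cc}(\gamma_0,\gamma_1)\le C\tau .
\end{equation}

Finally, the $s$-components of a metric space are the classes of points that can be joined by finite chains with steps of length at most $s$. Following Cheeger and Kleiner \cite{CK}, a space $Z$ has \emph{finite Lipschitz dimension} if there are a $1$-Lipschitz map $\phi\colon Z\to\R^k$ and a constant $C_\phi$ with the following property. For all $s>0$ and all $Q\subset\R^k$ with $\diam Q\le s$, the $s$-components of $\phi^{-1}(Q)$ have diameter at most $C_\phi s$.

\section{Details of the construction}

We first define a class of weighted Finsler half-spaces and reduce Theorem \ref{thm:main} to finite subsets. Then we estimate how much the geodesics are lifted, and use this in the Jacobian equation to verify $\CD(0,N)$. After that we choose a half-space for each of the three classes in Theorem \ref{thm:main}. The corollaries are proved at the end.

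\subsection{Definition of the half-space}

Let $M$ be a connected manifold with a smooth positive measure $\vol$, and let $r_*\ge0$. On $M\times(r_*,\infty)$, with second coordinate $r$, we consider finitely many smooth vector fields $e_I$. Their index set is a disjoint union $H\cup W\cup\{0\}$ with $m$ elements. We have $e_0=\partial_r$, and the other fields are tangent to the slices $M\times\{r\}$. The indices in $H$ are called horizontal, and those in $V=W\cup\{0\}$ vertical. The fields need not be linearly independent.

We call the family \emph{admissible}, with constants $\Lambda\ge1$ and $\beta\in(0,1]$, if the following hold.
\begin{enumerate}
\item[(A1)] On each slice the fields $e_I$, $I\in W$, span $TM$, and the Riemannian metric
$|w|_r=\min\{|v|:\sum_{I\ne0}v_Ie_I=w\}$ is complete.
\item[(A2)] There are smooth functions $c_{IJ}^K=-c_{JI}^K$ and $b_I$ such that
\[
 [e_I,e_J]=\frac1r\sum_{K\in W}c_{IJ}^Ke_K\qquad\text{and}\qquad\dive_{\vol\otimes\d r}e_I=\frac{b_I}r
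\]
for all $I,J$. Each of these functions $f$ satisfies $|f|\le\Lambda$ and $r|e_Lf|\le\Lambda$ for all $L$.
\item[(A3)] For all $\zeta\in\R^W$,
\[
 \sum_{J,K\in W}c_{0J}^K\zeta_J\zeta_K\ge\beta|\zeta|^2,\qquad\text{and}\qquad
 \sum_{I\in H}\sum_J\sum_{K\in W}(c_{IJ}^K)^2\le\frac{\beta^2}{16}.
\]
\end{enumerate}
Thus all brackets are vertical, and the fields with index in $W$ grow with the height at a definite rate.

For $p\in\R^m$ let $p_H,p_V,p_W$ be its coordinate projections, and set
\[
 E(p)=|p|+|p_V|,\qquad\HH(p)=\tfrac12E(p)^2 .
\]
The norm dual to $E$ is the one described before \eqref{eq:face}. For a covector $\omega$ we define
\[
 F^*(\omega)=E(p),\qquad\text{where }p_I=\omega(e_I).
\]
The function $E$ is singular on $\{p_V=0\}$, but by (A1) we have $p_V\ne0$ whenever $\omega\ne0$. Hence $F^*$ is a sum of two smooth Euclidean norms, and its dual $F$ is a Finsler structure. Since $|p|\le E(p)\le2|p|$, for $w\in TM$ we have
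\begin{equation}\label{eq:compare}
 \tfrac12\sqrt{|w|_r^2+v_0^2}\le F(w+v_0\partial_r)\le\sqrt{|w|_r^2+v_0^2}.
\end{equation}

Given $r_0>r_*$ and $\alpha>0$, our space is
\[
 X=M\times[r_0,\infty),\qquad\mm=r^\alpha\,\vol\otimes\d r,
\]
with the distance $\sfd$ obtained by minimizing the $F$-length of curves in $X$.

\subsection{Preliminary reductions and definitions}

\begin{lemma}\label{lma:finite}
Let $Z$ be a separable metric space and let $D,N<\infty$. If every finite subset of $Z$ embeds into a $\CD(0,N)$ space with distortion at most $D$, then so does $Z$.
\end{lemma}
\begin{proof}
Let $z_1,z_2,\dots$ be dense in $Z$, and let $f_n$ embed $\{z_1,\dots,z_n\}$ into a $\CD(0,N)$ space. The $\CD(0,N)$ condition is invariant under scaling of the distance and of the measure. So we may assume that $f_n$ multiplies distances by factors in $[1,D]$, and that the unit ball around $f_n(z_1)$ has measure one. Along a subsequence the targets, pointed at $f_n(z_1)$, converge to a $\CD(0,N)$ space, and $f_n(z_i)$ converges for each $i$. The limit map extends to $Z$ by completeness and has distortion at most $D$.
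\end{proof}

Next we fix notation for an admissible family. To a non zero covector $\omega$ with components $p$ we associate
\[
 E=E(p),\qquad v=\nabla\HH(p),\qquad\Omega_{IJ}=\omega([e_I,e_J])=\frac1r\sum_{K\in W}c_{IJ}^Kp_K .
\]
The matrix $\Omega$ is skew-symmetric. The geodesic with covector $\omega$ has velocity $\sum v_Ie_I$ and speed $E$. Differentiating $\HH$ gives
\[
 v_H=\frac E{|p|}p_H,\qquad v_V=\lambda p_V,\qquad\text{where }\lambda=\frac{E^2}{|p||p_V|},
\]
and therefore
\begin{equation}\label{eq:speed}
 |v_H|\le E\le|v_V|\le2E .
\end{equation}
This is how the flat face \eqref{eq:face} enters: the vertical speed is at least $E$, no matter how small $p_V$ is. From (A3) we get
\begin{equation}\label{eq:force}
 |\Omega v_H|\le\frac\beta{4r}E|p_V|\qquad\text{and}\qquad(\Omega v)_0\ge\frac\beta r\Big(\lambda|p_W|^2-\frac14E|p_V|\Big).
\end{equation}

The next lemma allows us to use Proposition \ref{prop:ohta} in $X$.

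\begin{lemma}\label{lma:convex}
There is a complete Finsler structure $\tilde F$ on $M\times(r_*,\infty)$, equal to $F$ near $X$, for which every minimizing geodesic between points of $X$ lies in $X$. In particular $(X,\sfd)$ is proper and geodesic.
\end{lemma}
\begin{proof}
Let $F_r$ be the restriction of $F$ to the slice at height $r$. The dual norm of $F_r$ is given by $F^*$ on covectors with $p_0=0$. For a fixed non zero covector on $M$ we have $\partial_rp_I=\Omega_{0I}$, so $\partial_r\HH(p)=(\Omega v)_0$. This is non negative by \eqref{eq:speed} and \eqref{eq:force}, because $p_W=p_V$. Hence $F_r$ is non increasing in $r$. Moreover, $F^2$ is strictly convex and even in the $\partial_r$-component. Thus
\begin{equation}\label{eq:trunc}
 F(w+v_0\partial_r)\ge F_r(w)\ge F_R(w)\qquad\text{for }r\le R,
\end{equation}
and the first inequality is strict if $v_0\ne0$.

Put $\tilde F=h(r)F$, where $h\ge1$ is smooth, equals $1$ near $[r_0,\infty)$ and is not integrable at $r_*$. Along a curve of finite $\tilde F$-length the height stays in a compact interval and converges. By \eqref{eq:trunc} and (A1) the projection of the curve to $M$ converges too. So $\tilde F$ is complete. If a curve between points of $X$ leaves $X$, then by \eqref{eq:trunc} replacing $r$ with $\max\{r,r_0\}$ makes it strictly shorter.
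\end{proof}

\subsection{Estimating the lift}

In this subsection and the next one, $u$ is a smooth local solution of \eqref{eq:HJ}, and $p,v,\Omega$ are associated with $\omega=\d u$. Thus $\nabla u=\sum v_Ie_I$. A dot denotes the derivative $\partial_t+\sum v_Ie_I$ along the flow. Applying $e_I$ to \eqref{eq:HJ} gives $\partial_tp_I=-\sum_Jv_Je_Ip_J$. Since $e_Ip_J-e_Jp_I=\Omega_{IJ}$, we obtain
\begin{equation}\label{eq:pdot}
 \dot p=-\Omega v,\qquad\dot r=v_0,\qquad\dot E=0 .
\end{equation}

\begin{lemma}\label{lma:lift}
We have $\displaystyle\frac{\d^2}{\d t^2}\log r\le-\frac\beta2\frac{|v_V|^2}{r^2}$ along the flow.
\end{lemma}
\begin{proof}
Since $v_V$ is parallel to $p_V$ and $\Omega$ is skew-symmetric, $p_V\cdot\Omega v_V=0$. So by \eqref{eq:pdot} and \eqref{eq:force},
\[
 \Big|\frac{\d}{\d t}|p_V|\Big|\le|\Omega v_H|\le\frac\beta{4r}E|p_V| .
\]
As $E=|p|+|p_V|$ is constant along the flow,
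\[
 \frac{|\dot\lambda|}\lambda=\Big(\frac1{|p_V|}-\frac1{|p|}\Big)\Big|\frac{\d}{\d t}|p_V|\Big|\le\frac{\beta E}{4r}.
\]
Now differentiate $\dot r=\lambda p_0$ and use \eqref{eq:force} and \eqref{eq:speed}:
\[
 \ddot r=-\lambda(\Omega v)_0+\frac{\dot\lambda}\lambda v_0
 \le-\frac\beta r|v_W|^2+\frac\beta{2r}E|v_V|
 \le-\frac\beta r|v_W|^2+\frac\beta{2r}|v_V|^2 .
\]
The second derivative of $\log r$ is $\ddot r/r-v_0^2/r^2$. The claim follows because $\beta\le1$ and $|v_V|^2=|v_W|^2+v_0^2$.
\end{proof}

\subsection{Verifying the $\CD(0,N)$ condition}

Here $C,C_0,C_1$ are positive constants depending only on $m,\Lambda,\beta$. Let $A=\nabla^2\HH(p)$. This matrix blows up as $p_V\to0$, so the error terms have to be measured relative to it.

\begin{lemma}\label{lma:hessian}
Let $p_V\ne0$. Then $A$ is positive definite and $|A|\le C|p|/|p_V|$. Let $\Gamma$ be an $m\times m$ matrix with $\Gamma q=\Gamma q_V$ for all $q\in\R^m$, and let $Q$ be the Hessian at $p$ of the function $q\mapsto\nabla\HH(q)\cdot\Gamma q$. Then
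\[
 |A^{-1/2}QA^{-1/2}|\le C|\Gamma| .
\]
\end{lemma}
\begin{proof}
Both $A$ and $Q$ are $0$-homogeneous in $p$, so we may assume $|p|=|\Gamma|=1$. Let $\Pi$ be the orthogonal projection onto the vectors of $\R^V$ that are orthogonal to $p_V$, and put $A_0={\rm Id}+\Pi/|p_V|$. For $\zeta=sp+\eta$ with $\eta\perp p$ we have
\[
 \zeta\cdot A\zeta=(\nabla E\cdot\zeta)^2+E|\eta|^2+E\frac{|\Pi\zeta|^2}{|p_V|}.
\]
Here $1\le E\le2$, $|\nabla E|\le2$ and $\nabla E\cdot p=E$. Hence $|s|\le|\nabla E\cdot\zeta|+2|\eta|$, and
\begin{equation}\label{eq:A0}
 \tfrac19A_0\le A\le6A_0 .
\end{equation}
This gives the first two claims. By the assumption on $\Gamma$,
\[
 \nabla\HH(q)\cdot\Gamma q=\big(|q|+|q_V|\big)\Big(\frac{q\cdot\Gamma q}{|q|}+\frac{q_V\cdot\Gamma q_V}{|q_V|}\Big).
\]
The four functions inside the brackets have bounded values and gradients at $p$. Two of them are smooth outside the origin and have bounded Hessians at $p$. The other two are $1$-homogeneous functions of $q_V$ alone. Their Hessians have norm at most $C/|p_V|$ and annihilate $\R^H$ and $p_V$, so they lie between $\pm C\Pi/|p_V|$. The product rule gives $-CA_0\le Q\le CA_0$, and \eqref{eq:A0} finishes the proof.
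\end{proof}

\begin{lemma}\label{lma:bochner}
The function $\theta=\sum_Ie_Iv_I$ satisfies
\[
 \dot\theta\le-\frac{\theta^2}{2m}+C\frac{E^2}{r^2}.
\]
Moreover $|\dot v|\le CE^2/r$.
\end{lemma}
\begin{proof}
By \eqref{eq:pdot} we have $\dot v=-A\Omega v$. The bound on $\dot v$ follows from $|\Omega|\le C|p_V|/r$ and Lemma \ref{lma:hessian}.

Define matrices $B$ and $\Gamma$ by
\[
 B_{IJ}=e_Jp_I,\qquad\Gamma_{IK}=\frac1r\sum_Jc_{IJ}^Kv_J\ \text{ for }K\in W,\qquad\Gamma_{IK}=0\ \text{ for }K\notin W.
\]
Then $e_Jv_I=(AB)_{IJ}$, $\Omega v=\Gamma p$ and $|\Gamma|\le CE/r$. Also $B=S-\frac12\Omega$ with $S$ symmetric, and so $\theta=\tr(AS)$. Commuting $e_I$ with the derivative along the flow gives
\begin{equation}\label{eq:commute}
\begin{split}
 \dot\theta&=\sum_Ie_I\dot v_I-\sum_{I,J}(e_Iv_J)(e_Jv_I)-\sum_{I,J}v_J[e_I,e_J]v_I\\
 &=\sum_Ie_I\dot v_I-\tr(ABAB)-\tr(\Gamma^TAB).
\end{split}
\end{equation}

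The expression $-A\Omega v$ for $\dot v$ depends on the point through $p$ and through the coefficients $c_{IJ}^K/r$. Write $A'[\zeta]$ for the derivative of $\nabla^2\HH$ at $p$ in the direction $\zeta$. Third derivatives are symmetric, so $A'[\zeta]\Gamma p=A'[\Gamma p]\zeta$. Therefore the derivative of $-A\Omega v$ with respect to $p$ is the matrix $-A'[\Gamma p]-A\Gamma-A\Omega A$, and
\[
 \sum_Ie_I\dot v_I=-\tr\big((A'[\Gamma p]+A\Gamma+A\Omega A)B\big)+\mathcal R .
\]
The term $\mathcal R$ collects the derivatives of the coefficients. By (A2),
\[
 |\mathcal R|\le C|A|\frac{|p_V|}{r^2}|v|\le C\frac{E^2}{r^2}.
\]

The symmetric matrix $Q=A'[\Gamma p]+A\Gamma+\Gamma^TA$ is the Hessian from Lemma \ref{lma:hessian}, with $\Gamma$ frozen at the point under consideration. Insert $B=S-\frac12\Omega$ into \eqref{eq:commute}. The product of a symmetric and a skew-symmetric matrix has zero trace, so
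\[
 \dot\theta=-\tr(ASAS)-\tr(QS)+\tfrac14\tr(A\Omega A\Omega)+\mathcal R .
\]
Here $\tr(A\Omega A\Omega)=-|A^{1/2}\Omega A^{1/2}|^2\le0$. With $\tilde S=A^{1/2}SA^{1/2}$, Lemma \ref{lma:hessian} gives
\[
 \dot\theta\le-|\tilde S|^2+C\frac Er|\tilde S|+C\frac{E^2}{r^2}\le-\frac12|\tilde S|^2+C\frac{E^2}{r^2}.
\]
Finally, $\theta^2=(\tr\tilde S)^2\le m|\tilde S|^2$.
\end{proof}

Now the lift can be set against the error term.

\begin{theorem}\label{thm:CD}
There are $\alpha,N<\infty$, depending only on $m,\Lambda,\beta$, such that $(X,\sfd,\mm)$ satisfies $\CD(0,N)$ for every admissible family and every $r_0>r_*$.
\end{theorem}
\begin{proof}
For a solution of \eqref{eq:HJ} put
\[
 \Theta=\dive_\mm\nabla u=\theta+\frac{b\cdot v}r+\alpha\frac{\dot r}r .
\]
By (A2) and the bound on $\dot v$, the derivative of $b\cdot v/r$ along the flow is at most $CE^2/r^2$. Lemmas \ref{lma:lift} and \ref{lma:bochner} therefore give
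\[
 \dot\Theta\le-\frac{\theta^2}{2m}+C_0\frac{E^2}{r^2}-\frac{\alpha\beta}2\frac{|v_V|^2}{r^2},
\]
with $C_0$ independent of $\alpha$. Take $\alpha=4C_0/\beta$. By \eqref{eq:speed},
\[
 \dot\Theta\le-\frac{\theta^2}{2m}-C_0\frac{|v_V|^2}{r^2}\qquad\text{and}\qquad|\Theta|\le|\theta|+C_1\frac{|v_V|}r .
\]
With $N=2m+C_1^2/C_0$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:riccati}
 \dot\Theta\le-\Theta^2/N .
\end{equation}

Let $\mu_0,\mu_1\ll\mm$ be compactly supported in $X$, and apply Proposition \ref{prop:ohta} to the structure $\tilde F$ of Lemma \ref{lma:convex}. The transport stays in $X$, near which $\tilde F=F$. By \eqref{eq:logJ} and \eqref{eq:riccati}, the function $t\mapsto J_t(x)^{1/N}$ is concave on $[0,1)$ for $\mu_0$-almost every $x$. By continuity it is concave on $[0,1]$. For $U\in\mathcal{DC}_N$ and $\psi(s)=s^NU(s^{-N})$, equation \eqref{eq:jac} gives
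\[
 U_\mm(\mu_t)=\int\psi\big((J_t/\rho_0)^{1/N}\big)\,\d\mu_0 .
\]
Since $\psi$ is convex and non increasing, \eqref{eq:CD} follows.
\end{proof}

By Lemma \ref{lma:finite}, it remains to embed each finite subset $Z_0\subset Z$ into one of these half-spaces, with $m,\Lambda,\beta$ and the distortion independent of $Z_0$. We will use the following consequence of \eqref{eq:compare}. A minimizing geodesic $[0,1]\to X$ of length $\ell$ that starts at height $r_0$ has velocity $\sum v_Ie_I$, where
\begin{equation}\label{eq:controls}
 |v|\le2\ell,\qquad\text{and along it}\qquad r\le r_0+2\ell .
\end{equation}

\subsection{Embedding nilpotent groups}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
We use the notation of Section \ref{sec:spaces}. Let $M=G$ with its Haar measure. Put $r_*=0$ in the Carnot case and $r_*=\frac12$ in the Riemannian case. For $\delta>0$ define
\[
 e_{a,j}=(\delta r)^jr^{d_a-1}X_a,\qquad0\le j\le d_a .
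\]
The horizontal indices are the pairs $(a,0)$ with $d_a=1$, and the other pairs form $W$. The fields with $j\ge1$ are the small perturbation mentioned in the Introduction. They span $TG$, and the metrics of the slices are left-invariant, so (A1) holds. All the fields are divergence free, and
\[
 [e_0,e_{a,j}]=\frac{d_a-1+j}re_{a,j},\qquad
 [e_{a,j},e_{b,l}]=\frac1r\sum_cC_{ab}^c\,r^{d_a+d_b-d_c}e_{c,j+l}.
\]
In the last sum $j+l\le d_c$ and $d_c\ge2$, so $(c,j+l)\in W$. The exponents of $r$ are non positive, and they vanish in the Carnot case. This gives (A2), with $\Lambda$ independent of $\delta$.

The number $d_a-1+j$ is zero on $H$ and at least one on $W$. Multiplying all the $X_a$ by one small constant only rescales $\sfd_G$, and it makes the $C_{ab}^c$ as small as we wish. After this (A3) holds with $\beta=1$.

Let $Z_0\subset G$ be finite, $\delta=(1+2\diam Z_0)^{-1}$ and $r_0\le1$, with $r_0=1$ in the Riemannian case. We map $x$ to $(x,r_0)$. For $x,y\in Z_0$ let $\ell=\sfd((x,r_0),(y,r_0))$. Curves in the slice at height $r_0$ show that $\ell\le\sfd_G(x,y)$. By \eqref{eq:controls} we then have $\delta r\le1$ along a minimizing geodesic. Its projection to $G$ thus has velocity $\sum u_aX_a$ with
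\[
 |u_a|\le C\ell(r_0+\ell)^{d_a-1}.
\]
Lemma \ref{lma:box} gives $\sfd_G(x,y)\le C(r_0+\ell)$, with $C$ independent of $Z_0$ and $r_0$.

In the Carnot case we choose $r_0$ so small that $2Cr_0$ is less than all non zero distances in $Z_0$. Then $\sfd_G(x,y)\le2C\ell$. In the Riemannian case the same inequality holds if $\ell\ge1$. If $\ell<1$, the projected curve itself has length at most a constant times $\ell$.
\end{proof}

\subsection{Embedding sub-Riemannian manifolds}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Embed $M_0$ smoothly into $M=\R^n$, and let $\vol$ be the Lebesgue measure. Let $\pi$ be the projection of a tubular neighbourhood onto $M_0$. Lift the $X_i$ through $\pi$ and cut them off. This gives compactly supported fields on $\R^n$, still denoted by $X_i$, that are $\pi$-related to the original ones on a compact neighbourhood $O$ of $M_0$. The brackets $X_w$ are then $\pi$-related there too.

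Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For constants $L,L'\ge1$ define
\[
 e_w=\chi(r)(Lr)^{|w|-1}X_w\quad(1\le|w|\le s),\qquad e_j'=L'r^s\partial_j\quad(1\le j\le n).
\]
The horizontal indices are the words of length one, and the remaining fields are indexed by $W$. Each slice has a metric comparable to the Euclidean one, so (A1) holds. We have $[e_j',e_l']=0$ and
\begin{align*}
 [e_0,e_j']&=\frac sre_j', &
 [e_0,e_w]&=\frac{|w|-1}re_w+\chi'(r)(Lr)^{|w|-1}X_w,\\
 [e_j',e_w]&=\chi(r)(Lr)^{|w|-1}\sum_l(\partial_jX_w^l)e_l', &
 [e_w,e_{w'}]&=\chi(r)^2(Lr)^{|w|+|w'|-2}[X_w,X_{w'}].
\end{align*}
We choose the functions $c_{IJ}^K$ as follows.
\begin{itemize}
\item The term containing $\chi'$ is expanded in the fields $e_j'$. For fixed $L$ the coefficients are $O(1/L')$.
\item If $|w|+|w'|\le s$, the Jacobi identity writes $[X_w,X_{w'}]$ as a combination, with universal constant coefficients, of the $X_{w''}$ with $|w''|=|w|+|w'|$. This gives coefficients that are constant multiples of $\chi/L$.
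\item If $|w|+|w'|>s$, we expand in the $e_j'$. The coefficients contain the non negative power $r^{|w|+|w'|-1-s}$, and for fixed $L$ they are $O(1/L')$.
\end{itemize}
All the $c_{IJ}^K$ and $b_I$ are smooth on $\R^n\times[0,\infty)$. Each of them either has compact support, or depends only on $r$ and is constant for $r\ge2$. So (A2) holds.

First multiply the $X_i$ by a small constant, which makes the coefficients of $[e_j',e_w]$ small for $|w|=1$. Then take $L$ large, and then $L'$ large. This gives (A3) with $\beta=\frac12$.

Let $0<r_0<1$, $x,y\in M_0$ and $\ell=\sfd((x,r_0),(y,r_0))$. As before, $\ell\le\sfd_{cc}(x,y)$. Put $\tau=r_0+\ell$, and suppose that $\tau$ is below a small fixed constant. By \eqref{eq:controls}, a minimizing geodesic then stays in $O\times(0,1]$. On $O$ each $\pi_*\partial_j$ is a bounded combination of the $X_w$ with $|w|\le s$. So the image of the geodesic under $\pi$ has velocity $\sum u_wX_w$ with
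\[
 |u_w|\le C(\tau^{|w|}+\tau^{s+1})\le C\tau^{|w|}.
\]
By \eqref{eq:NSW}, $\sfd_{cc}(x,y)\le C(r_0+\ell)$. For larger $\tau$ this holds because $M_0$ has finite diameter. Given a finite set $Z_0$, we finish by taking $r_0$ small, as in the Carnot case.
\end{proof}

\subsection{Embedding spaces of finite Lipschitz dimension}

Let $Z_0$ be a finite subset of a space as in Theorem \ref{thm:main}(iii). In this subsection all constants depend only on $k$, $C_\phi$ and the doubling constant, and $\asymp$ means equality up to such constants. We first build a map that is of class $C^{3/2}$ relative to $\phi$.

\begin{lemma}\label{lma:jet}
There are $n\le C$ and maps $\psi\colon Z_0\to\R^n$ and $\sigma\colon Z_0\to\R^{n\times k}$ with the following property. For $z,z'\in Z_0$ at distance $d$, put
\[
 \Delta=\phi(z')-\phi(z),\qquad P(z,z')=\psi(z')-\psi(z)-\sigma(z)\Delta .
\]
Then
\begin{equation}\label{eq:jet}
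 |\sigma(z)-\sigma(z')|\le Cd^{1/2}\qquad\text{and}\qquad|\Delta|+|P(z,z')|^{2/3}\asymp d .
\end{equation}
\end{lemma}
\begin{proof}
Fix a smooth $h\colon\R^k\to[0,1]$ that is supported in $[-1,1]^k$ and equals $1$ on $[-\frac12,\frac12]^k$. Let $s>0$. For $i\in\Z^k$ and an $s$-component $U$ of $Z_0\cap\phi^{-1}(si+[-2s,2s]^k)$ set
\[
 f_{i,U}=\mathbf 1_U\,h(\phi/s-i),\qquad g_{i,U}=s^{-1}\mathbf 1_U\,(\nabla h)(\phi/s-i).
\]
We have $\diam U\le C_2s$ for a constant $C_2\ge1$. For fixed $i$ the sets $U$ are $s$-separated. So, by doubling, the pairs $(i,U)$ can be coloured with $q\le C$ colours in such a way that the sets of two pairs of the same colour are more than $2C_2s$ apart. Summing within each colour gives maps $f_s\colon Z_0\to\R^q$ and $g_s\colon Z_0\to\R^{q\times k}$ with $|f_s|\le C$ and $|g_s|\le C/s$.

Suppose $d\le s$. If one of $z,z'$ lies in $U$ and is mapped by $\phi$ into $si+[-s,s]^k$, then both lie in $U$. Otherwise $f_{i,U}$ and $g_{i,U}$ vanish at both points. Taylor's formula therefore gives, for $P_s=f_s(z')-f_s(z)-g_s(z)\Delta$,
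\begin{equation}\label{eq:large}
 |g_s(z)-g_s(z')|\le C|\Delta|/s^2,\qquad|P_s|\le C|\Delta|^2/s^2\qquad\text{if }s\ge d .
\end{equation}
For every $s$ we have
\begin{equation}\label{eq:small}
 |g_s(z)-g_s(z')|\le C/s,\qquad|P_s|\le C(1+|\Delta|/s).
\end{equation}
Next suppose $C_2s<d\le2C_2s$, and choose $(i,U)$ with $f_{i,U}(z)=1$. Then $z'$ lies in no set of the same colour, so
\begin{equation}\label{eq:middle}
 |P_s|\ge1-C|\Delta|/s\qquad\text{if }C_2s<d\le2C_2s .
\end{equation}

Let $\mathcal J$ be the finite set of integers $j$ for which $s=2^j$ satisfies the condition in \eqref{eq:middle} for some pair of points of $Z_0$. For a large integer $L$ put $n=qL$. Define the $l$-th blocks of $\psi$ and $\sigma$, for $l=1,\dots,L$, by
\[
 \psi_l=\sum_{j\in\mathcal J,\ j\equiv l\ ({\rm mod}\ L)}2^{3j/2}f_{2^j},\qquad
 \sigma_l=\sum_{j\in\mathcal J,\ j\equiv l\ ({\rm mod}\ L)}2^{3j/2}g_{2^j}.
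\]
Sum \eqref{eq:large} over the scales $s\ge d$ and \eqref{eq:small} over the scales $s<d$. Since $|\Delta|\le d$, this gives the upper bounds in \eqref{eq:jet}.

For the lower bound take $s=2^j$ as in \eqref{eq:middle} and look at the block containing $j$. If $2^L\ge2C_2$, the larger scales in this block satisfy \eqref{eq:large}. Thus
\[
 |P(z,z')|\ge\big(1-C2^{-3L/2}\big)s^{3/2}-Cd^{1/2}|\Delta| .
\]
For a large constant $L$ this implies $d\le C(|\Delta|+|P(z,z')|^{2/3})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Let $M=\R^k\times\R^n$, with coordinates $(x,y)$ and the Lebesgue measure, and let $r_*=0$. We first extend $\sigma$ to the half-space. For $z\in Z_0$ define
\[
 y_z=y-\psi(z)-\sigma(z)(x-\phi(z)),\qquad\tau_z=\big(r^6+|x-\phi(z)|^6+|y_z|^4\big)^{1/6}.
\]
If $z,z'$ are at distance $d$, then $y_z-y_{z'}=P(z,z')+(\sigma(z')-\sigma(z))(x-\phi(z'))$. Together with \eqref{eq:jet} this gives
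\[
 \tau_z\le C(\tau_{z'}+d)\qquad\text{and}\qquad d^{3/2}\le C\big((\tau_z+\tau_{z'})^{3/2}+d^{1/2}\tau_{z'}\big).
\]
The second inequality implies $d\le C(\tau_z+\tau_{z'})$. At a given point of the half-space let $\tau=\min_z\tau_z$, and let the minimum be attained at $z_*$. Then
\begin{equation}\label{eq:tau}
 \tau_z\asymp\tau+\sfd_Z(z,z_*).
\end{equation}

By Vol'berg and Konyagin \cite{VK}, $Z_0$ carries a doubling measure $\nu$ whose doubling constant is bounded in terms of that of $Z$. For a large constant $\kappa$ put
\[
 \omega_z=\frac{\nu(\{z\})\tau_z^{-\kappa}}{\sum_{z'}\nu(\{z'\})\tau_{z'}^{-\kappa}},\qquad a=\sum_z\omega_z\sigma(z).
\]
Using \eqref{eq:tau} and summing over dyadic annuli around $z_*$, we get $\sum_z\omega_z\tau_z^{1/2}\le C\tau^{1/2}$. Also $|\sigma(z)-\sigma(z_*)|\le C\tau_z^{1/2}$ by \eqref{eq:jet} and \eqref{eq:tau}. Hence
\begin{equation}\label{eq:a}
 |a-\sigma(z)|\le C\tau_z^{1/2}\qquad\text{for all }z\in Z_0 .
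\end{equation}
Let $a_i$ be the columns of $a$. For a small constant $\eta$ our fields are
\[
 e_i=\eta(\partial_{x_i}+a_i\cdot\partial_y)\quad(1\le i\le k),\qquad e_l'=r^{1/2}\partial_{y_l}\quad(1\le l\le n).
\]
The $e_i$ are horizontal, and the $e_l'$ are indexed by $W$. Since $a$ is bounded, (A1) holds. Together with $e_0$ the fields form a basis, so the functions $c_{IJ}^K$ are uniquely determined.

We check (A2) and (A3) at a point $(\bar x,\bar y,\bar r)$. Freeze $\tau$ and $z_*$ at this point and use the coordinates
\[
 \hat x=\frac{x-\bar x}\tau,\qquad\hat y=\frac{y-\bar y-\sigma(z_*)(x-\bar x)}{\tau^{3/2}},\qquad\hat r=\frac r\tau .
\]
At the point we have $\hat r\le1$. In these coordinates $\tau_z^6$, divided by its value at the point, is a polynomial with bounded coefficients. This is because $\tau\le\tau_z$ and $\tau|\sigma(z)-\sigma(z_*)|\le C\tau_z^{3/2}$. So the derivatives of $\omega_z$ up to order two are at most $C\omega_z$ at the point. Consequently $\hat a=\tau^{-1/2}(a-\sigma(z_*))$ and its derivatives up to order two are bounded there.

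Write $\hat e_i=\partial_{\hat x_i}+\hat a_i\cdot\partial_{\hat y}$. Then $\tau e_0=\partial_{\hat r}$, $\tau e_i=\eta\hat e_i$ and $\tau e_l'=\hat r^{1/2}\partial_{\hat y_l}$. With $e'=(e_1',\dots,e_n')$ we obtain
\begin{align*}
 r[e_0,e_l']&=\tfrac12e_l', & r[e_0,e_i]&=\eta\,\hat r^{1/2}(\partial_{\hat r}\hat a_i)\cdot e',\\
 r[e_l',e_i]&=\eta\,\hat r\,(\partial_{\hat y_l}\hat a_i)\cdot e', & r[e_i,e_j]&=\eta^2\hat r^{1/2}(\hat e_i\hat a_j-\hat e_j\hat a_i)\cdot e',
\end{align*}
and $r\dive e_i=\eta\,\hat r\dive_{\hat y}\hat a_i$. The remaining brackets and divergences vanish. The coefficients are bounded, and they stay bounded after applying any of the operators $re_L=\hat r\,\tau e_L$. This is (A2). For small $\eta$ we also get (A3), with $\beta=\frac12$.

Finally, map $z$ to $\iota(z)=(\phi(z),\psi(z),r_0)$, and let $z,z'$ be at distance $d\ge r_0$. Join $\iota(z)$ to $\iota(z')$ by rising to height $d$, following a straight segment, and descending. On the segment $\tau_z\le Cd$. So \eqref{eq:jet} and \eqref{eq:a} give $|\psi(z')-\psi(z)-a\Delta|\le Cd^{3/2}$ there, and the segment has length at most $Cd$. Thus $\sfd(\iota(z),\iota(z'))\le Cd$.

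On the other hand, \eqref{eq:a} gives $|e_I(\tau_z^6)|\le C\tau_z^5$ for each field of the family. Hence $\tau_z$ is $C$-Lipschitz on $X$. Since $\tau_z(\iota(z))=r_0$ and $\tau_z(\iota(z'))\ge d/C$, we have $d\le C(r_0+\sfd(\iota(z),\iota(z')))$. It remains to take $r_0$ small.
\end{proof}

\subsection{Failure of the non-embedding theorem}

Theorem \ref{thm:main}(i) shows that the conclusion of Theorem \ref{thm:HS} is false for $\CD(0,N)$ targets, for every non abelian group and a suitable $N$. We finish with the two corollaries.

\begin{proof}[Proof of Corollary \ref{cor:groups}]
Suppose that the group embeds quasi-isometrically into a $\CD(0,N)$ space. By doubling, the image of a word ball of radius $R$ is covered by polynomially many unit balls. The preimage of a unit ball has bounded cardinality. So the group has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{Gromov}.

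Conversely, by Malcev's theorem a finitely generated virtually nilpotent group has a finite index subgroup that is a cocompact lattice in a simply connected nilpotent Lie group. The two groups are quasi-isometric, and Theorem \ref{thm:main}(i) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:banach}]
Apply Theorem \ref{thm:main}(i) to the five dimensional Heisenberg group with its Carnot--Carath\'eodory distance. This group has no bi-Lipschitz embedding into a Banach space with the Radon--Nikodym property \cite{CKRNP,LN}. By Naor and Young \cite{NY}, it has $n$-point subsets of $L^1$-distortion at least $c\sqrt{\log n}$.

For the second claim apply Theorem \ref{thm:main}(iii) to the limit of the Laakso graphs \cite{Laakso}. This space is doubling and has Lipschitz dimension one \cite{CK}. By Mendel and Naor \cite[Section 3]{MN} it is not Markov $p$-convex for any finite $p$. Markov $p$-convexity is a bi-Lipschitz invariant that passes to subsets, so the target does not have it either.
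\end{proof}

\end{document}
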